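\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Levi}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{criterion}[theorem]{Criterion}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Minimal periods\\ and subvarieties of $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

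\begin{abstract}
By a theorem of Buser and Sarnak, there are principally polarised abelian $g$-folds whose non-zero periods all have squared length at least $g/\pi e$; on the other hand, every Jacobian has a period of squared length $O(\log g)$. For large $g$, we determine the least codimension of a subvariety of $\A_g$ along which such a drop can occur. We show that every subvariety of codimension at most $g-2$ contains an abelian variety whose period lattice attains the Minkowski--Hlawka density up to a power of $g$. This holds for every type of polarisation, and it fails in codimension $g-1$. The proof relies on a lower bound for the number of negative eigenvalues of the Levi form of a truncated Epstein zeta function. We give applications to Seshadri constants and syzygies, and a version for successive minima which reaches codimension of order $g^2/\log g$.
\end{abstract}
\maketitle

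\begin{section}{Introduction}

The problem of minimal periods is to understand how long the shortest period of an abelian variety can be, when the abelian variety moves in a given family. It goes back to Buser and Sarnak \cite{BS}, who used it to tell Jacobians apart from general abelian varieties; this is one of the approaches to the Schottky problem surveyed in \cite{Gru}.

Let us first fix the terminology. Let $\A_D$ be the moduli space of complex abelian $g$-folds with a polarisation of type $D=(d_1,\dots,d_g)$; when the polarisation is principal we write $\A_g$. A point $(A,L)$ of $\A_D$ is a torus $V/\Lambda$ with a positive Hermitian form $H$ on $V$, and $L^g=g!\,d_1\cdots d_g$. The elements of $\Lambda$ are the periods, and the Buser--Sarnak invariant is
$$ m(A,L):=\min\{H(x,x)\mid x\in \Lambda,\ x\neq 0\}\,. $$
An averaging argument, due to Buser and Sarnak for principal polarisations and to Bauer \cite{Bau} in general, shows that some point of $\A_D$ satisfies
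\begin{equation}\label{BSbound}
m(A,L)\geq \frac{1}{\pi}\,(2L^g)^{1/g}\,.
\end{equation}
This is the Minkowski--Hlawka bound for period lattices; on $\A_g$, the right hand side is asymptotic to $g/\pi e$.

Along a subvariety the situation can be very different. On the Jacobian locus we have $m\leq \frac{3}{\pi}\log(4g+3)$ by \cite{BS}, and there is a similar bound on the Prym locus \cite{Bau}. On the locus of products $\A_1\times \A_{g-1}$, the invariant is at most $2/\sqrt3$. In this paper, we ask how large a subvariety can be if all its members have a short period. We will use the following definition.

\begin{definition}[Thick abelian variety]\label{thick}
A polarised abelian $g$-fold $(A,L)$ is thick if
$$ m(A,L)\geq \frac{1}{\pi}\,\big(g^{-77}L^g\big)^{1/g}\,. $$
\end{definition}

The ratio between this bound and (\ref{BSbound}) is $1-O(\log g/g)$. Equivalently, $(A,L)$ is thick if its period lattice gives a sphere packing of density at least $g^{-77}2^{-2g}$. We have not tried to optimise any constant. By a subvariety we mean an irreducible closed analytic subset. Our main result is the following:

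\begin{theorem}[= Theorem \ref{main}]\label{main_intro}
Let $g\geq 10^4$ and let $D$ be any type. Every subvariety of $\A_D$ of codimension at most $g-2$ contains a thick abelian variety.
\end{theorem}

There is no hypothesis on the degree or on the singularities of the subvariety. The bound on the codimension is optimal for every $D$, see Remark \ref{sharp}.

Averaging needs a mean value formula, which is available on homogeneous families; see for instance \cite{Aut} for abelian varieties with cyclotomic multiplication. For arbitrary subvarieties, the closest earlier result is the pseudoconcavity of $\A_g$, due to Andreotti and Grauert \cite{AG} and generalised by Borel \cite{Bor}. It concerns a sufficiently small neighbourhood of the boundary, and it does not give a bound comparable with (\ref{BSbound}). To the best of our knowledge, Theorem \ref{main_intro} is new already for divisors.

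\smallskip

What we prove is that $\A_D$ is concave in $g-1$ directions all the way from the boundary to the thick locus. The exhaustion function we use is a truncated Epstein zeta function. Up to an error term, its Levi form is the integral of an explicit Hermitian form against a measure on the unit sphere of $\C^g$, and in Section \ref{sphere} we show that such an integral has many negative eigenvalues whatever the measure is. The error term is controlled by the functional equation of the theta series. The idea of studying an extremum of the Epstein zeta function through its second derivatives appears in \cite{ERS}, see also \cite{SS}; the maximum principle is used to study subvarieties of $\A_g$ in \cite{GMST}. The same concavity gives a theorem of Lefschetz type.

\begin{theorem}[= Theorem \ref{Lefschetz}]
Let $g\geq 10^4$ and let $X$ be the cover of $\A_D$ defined by a torsion free subgroup of finite index of the modular group. There is a compact submanifold with boundary $K\subset X$, all of whose points are thick, such that the pair $(X,K)$ is $(g-2)$-connected.
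\end{theorem}

Combining Theorem \ref{main_intro} with results of Lazarsfeld, Bauer, Pareschi and Popa, we obtain the following consequences.

\begin{corollary}[= Corollaries \ref{forms}, \ref{Seshadri} and \ref{syzygies}]
Let $g\geq 10^4$ and let $Z$ be an algebraic subvariety of $\A_D$ of codimension at most $g-2$.
\begin{enumerate}
\item Any $g-2$ Siegel modular forms of degree $g$ and positive weight have a thick common zero;
\item the very general member of $Z$ has Seshadri constant at least $\frac14(g^{-77}L^g)^{1/g}$;
\item if $L^g>g^{77}(4(p+2)g)^g$, then some member of $Z$ satisfies property $(N_p)$.
\end{enumerate}
\end{corollary}

From codimension $g-1$ onwards short periods can not always be avoided; however, we can still bound the dimension of their span.

\begin{theorem}[= Theorem \ref{higher}]\label{higher_intro}
Let $g\geq 2$ and $r\geq 1$ satisfy $g\geq 800\,r\log g$. Every subvariety of $\A_g$ of codimension less than $r(g-r)$ contains an abelian variety whose periods with
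$$ H(x,x)\leq \frac{g-80\,r\log g}{\pi e} $$
span a real vector space of dimension at most $2r-2$.
\end{theorem}

We do not know whether the factor $g^{-77}$ can be removed. We also expect that a subvariety whose very general member is simple contains thick points in a much wider range of codimensions, but we do not prove this.
\end{section}

\begin{section}{Measures on the sphere and Hermitian forms}\label{sphere}

This section is pure linear algebra. Let $\Sym_g$ be the space of complex symmetric $g\times g$ matrices, with the norm $\|\xi\|^2=\sum_{i,k}|\xi_{ik}|^2$. Let $\mu$ be a finite positive measure on the unit sphere of $\C^g$. It defines two positive semi-definite Hermitian forms on $\Sym_g$:
$$ \alpha(\xi):=\int |{}^tu\,\xi\, u|^2\,d\mu(u)\,,\qquad \beta(\xi):=\int |\xi u|^2\,d\mu(u)\,. $$
The unitary group acts isometrically on $\C^g$ and, by congruence, on $\Sym_g$. We can thus choose co-ordinates such that
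$$ \int uu^*\,d\mu=\mathrm{diag}(\lambda_1,\dots,\lambda_g)\,,\qquad \lambda_1\geq\cdots\geq\lambda_g\geq 0\,. $$
Let $U_j$ be the span of the first $j$ co-ordinate vectors, and let
$$ T_j:=\sum_{i>j}\lambda_i=\int \dist(u,U_j)^2\,d\mu\,,\qquad M_{ik}:=\int |u_i|^2|u_k|^2\,d\mu\,. $$
Since $u$ is a unit vector, $\sum_i M_{ik}=\lambda_k$.

The matrices $E_{ii}$ and $(E_{ik}+E_{ki})/\sqrt2$, for $i<k$, form an orthonormal basis of $\Sym_g$. In this basis $\beta$ is diagonal, with entries $(\lambda_i+\lambda_k)/2$. The diagonal entries of $\alpha$ are $M_{ii}$ and $2M_{ik}$ respectively. Let $S_j$ be the span of the basis elements with at least one index $\leq j$; it has dimension $j(2g-j+1)/2$, and
\begin{equation}\label{betalow}
\beta(\xi)\geq \tfrac12\lambda_j\|\xi\|^2\qquad \forall\,\xi\in S_j\,.
\end{equation}

\begin{lemma}\label{trace}
If $\lambda_j>0$, the trace of $\alpha|_{S_j}$ with respect to the inner product $\beta|_{S_j}$ is at most $j+3T_j/\lambda_j$.
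\end{lemma}
\begin{proof}
The trace is equal to
$$ \sum_{i,k\leq j}\frac{2M_{ik}}{\lambda_i+\lambda_k}+\sum_{k\leq j<i}\frac{4M_{ik}}{\lambda_i+\lambda_k}\,, $$
where the first sum runs over ordered pairs. We have $\frac{2}{\lambda_i+\lambda_k}\leq \frac12(\frac1{\lambda_i}+\frac1{\lambda_k})$ and $M$ is symmetric, so the first sum is at most $\sum_{i,k\leq j}M_{ik}/\lambda_k$. The second one is at most $4\sum_{k\leq j<i}M_{ik}/\lambda_k$. The total is therefore at most
$$ \sum_{k\leq j}\frac{1}{\lambda_k}\sum_{i=1}^gM_{ik}+\frac{3}{\lambda_j}\sum_{i>j}\sum_{k=1}^gM_{ik}=j+\frac{3T_j}{\lambda_j}\,. $$
\end{proof}

\begin{proposition}\label{index}
Let $g\geq 125$ and $1\leq r\leq g/5$. There is a complex subspace $S\subset \Sym_g$ of dimension at least $r(g-r)$ such that
$$ (g-4r)\,\alpha(\xi)-2\beta(\xi)\leq -g^{-30r}\,T_{r-1}\|\xi\|^2\qquad \forall\,\xi\in S\,. $$
\end{proposition}
\begin{proof}
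Write $Q:=(g-4r)\alpha-2\beta$, and define
$$ c_i:=\frac{1}{4g}\quad\text{for } r\leq i<4r\,,\qquad c_i:=\frac{\min\{i,g-i\}}{12}\quad\text{for } 4r\leq i\leq g\,. $$
Let $j$ be the least index $\geq r$ such that $T_j\leq c_j\lambda_j$; it exists because $T_g=0$.

We first bound $\lambda_j$ from below. For $r\leq i<j$ we have $T_{i-1}=T_i+\lambda_i\leq(1+1/c_i)T_i$, whereas $T_{j-1}\leq (1+c_j)\lambda_j\leq g\lambda_j$. Using $1+12/n\leq (1+1/n)^{12}$, we get
$$ \prod_{i=r}^{g-1}\Big(1+\frac1{c_i}\Big)\leq (1+4g)^{3r}\prod_{1\leq n\leq g/2}\Big(1+\frac1n\Big)^{24}\leq g^{4r+24}\,. $$
Hence $\lambda_j/g\geq g^{-4r-26}T_{r-1}\geq g^{-30r}T_{r-1}$, and it is enough to find $S$ on which $Q(\xi)\leq -\frac{\lambda_j}{g}\|\xi\|^2$. There are two cases.

Suppose that $j<4r$. Let $S$ be the span of the basis elements with one index $\leq j$ and one index $>j$. Its dimension is $j(g-j)$, which is at least $r(g-r)$ because $r\leq j\leq g-r$. For $\xi$ in $S$ and $|u|=1$, the Cauchy--Schwarz inequality gives $|{}^tu\xi u|^2\leq 2\|\xi\|^2\dist(u,U_j)^2$. Together with (\ref{betalow}), this yields
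$$ Q(\xi)\leq (2gT_j-\lambda_j)\|\xi\|^2\leq -\tfrac12\lambda_j\|\xi\|^2\,. $$

Suppose now that $j\geq 4r$. By the minimality of $j$ we have $T_{j-1}>0$, so $\lambda_j>0$. Let $q:=g-4r+1$. Diagonalise $\alpha$ with respect to $\beta$ on $S_j$, and let $S$ be the sum of the eigenspaces with eigenvalue less than $2/q$. On $S$ we have
$$ Q(\xi)\leq \Big(\frac{2(q-1)}{q}-2\Big)\beta(\xi)=-\frac2q\,\beta(\xi)\leq-\frac{\lambda_j}{g}\|\xi\|^2\,. $$
The eigenvalues are non-negative, so by Lemma \ref{trace} at most $\frac q2(j+3c_j)$ of them are $\geq 2/q$. Therefore
$$ 2\dim S\geq j(2g-j+1)-q(j+3c_j)=P-3qc_j\,,\qquad P:=j(g+4r-j)\,. $$
One of the two factors of $P$ is at least $g/2$, so $3qc_j\leq \frac g4\min\{j,g-j\}\leq P/2$. Moreover, $P$ is concave in $j$ and equal to $4rg$ both at $j=4r$ and at $j=g$. We conclude that $\dim S\geq P/4\geq rg$.
\end{proof}
\end{section}

\begin{section}{Periods, theta series and the Epstein zeta function}\label{periods}

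We collect here what we need about period lattices; for background on abelian varieties see \cite{BL}. Fix a lattice $\Lambda$ of rank $2g$ with an alternating form $\omega$ of type $D$, and let $V:=\Lambda\otimes\R$ and $d:=d_1\cdots d_g$. The Siegel space $\HH_g$ parametrises the complex structures $J$ on $V$ for which $\omega$ is the imaginary part of a positive Hermitian form $H$, and
$$ \A_D=Sp(\Lambda)\backslash \HH_g\,. $$
We write $|x|^2$ for $H(x,x)$; for a fixed $x$ in $V$, this is a function on $\HH_g$. At every point of $\HH_g$, the lattice $\Lambda$ has covolume $d$. We will work with the two lattices of covolume one
$$ \Lambda_1:=d^{-1/2g}\Lambda\,,\qquad \Lambda_2:=\{x\in V\mid \omega(x,\Lambda_1)\subset\Z\}\,. $$
Both are preserved by $Sp(\Lambda)$, and both are equal to $\Lambda$ if the polarisation is principal. Their theta series are
$$ \theta_i(y):=\sum_{x\in\Lambda_i}e^{-\pi y|x|^2}\,,\qquad y>0\,. $$
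The Euclidean dual of $\Lambda_1$ is $J\Lambda_2$, which is isometric to $\Lambda_2$; so Poisson summation reads $\theta_1(1/y)=y^g\theta_2(y)$. Evaluating and differentiating at $y=1$, we obtain
\begin{equation}\label{functional}
\theta_1(1)=\theta_2(1)=:\Theta\,,\qquad -\theta_1'(1)-\theta_2'(1)=g\,\Theta\,.
\end{equation}
We will also use the following inequality, where $\langle\,,\rangle$ is the real part of $H$.

\begin{lemma}[Banaszczyk, cf. \cite{Ban} Section 1]\label{covariance}
For every unit vector $v$ of $V$ and every $y>0$,
$$ \sum_{x\in\Lambda_i}\langle x,v\rangle^2e^{-\pi y|x|^2}\leq\frac{\theta_i(y)}{2\pi y}\,. $$
\end{lemma}
\begin{proof}
Let $t$ be real. By Poisson summation, and pairing $x$ with $-x$ in the Euclidean dual $\Lambda_i^*$,
$$ \sum_{x\in\Lambda_i}e^{-\pi y|x|^2}\cos(2\pi t\langle x,v\rangle)=y^{-g}\sum_{x\in\Lambda_i^*}e^{-\pi|x+tv|^2/y}\geq e^{-\pi t^2/y}\,\theta_i(y)\,. $$
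Both sides are even in $t$ and they agree at $t=0$; now compare the coefficients of $t^2$.
\end{proof}

From now on, $g\geq2$ and $r\geq1$ are integers such that
\begin{equation}\label{standing}
g\geq 800\,r\log g\,.
\end{equation}
This forces $g\geq 5000\,r$; for $r=1$, it holds as soon as $g\geq 10^4$.

\begin{definition}[Truncated Epstein zeta function]\label{Phi}
Let
$$ \sigma:=g-4r-1\,,\qquad f(a):=\int_1^\infty e^{-\pi ay}y^{\sigma-1}\,dy\,. $$
We define a function on $\HH_g$ by
$$ \Phi_r:=\sum_{i=1,2}\ \sum_{0\neq x\in\Lambda_i}f(|x|^2)=\int_1^\infty\big(\theta_1(y)+\theta_2(y)-2\big)\,y^{\sigma-1}\,dy\,. $$
\end{definition}

Integrating from $0$ rather than from $1$, we would get $\Gamma(\sigma)(\pi a)^{-\sigma}$ in place of $f(a)$, and the series would diverge because $\sigma<g$. Comparing the two integrals we see that
\begin{equation}\label{flow}
f(a)\geq \Gamma(\sigma)(\pi a)^{-\sigma}-1\,.
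\end{equation}
Since $f$ and its derivatives decay exponentially, $\Phi_r$ is smooth and can be differentiated term by term. It is invariant under $Sp(\Lambda)$, so it descends to $\A_D$.

\begin{lemma}\label{proper}
The sublevel sets of $\Phi_r$ in $\A_D$ are compact.
\end{lemma}
\begin{proof}
By (\ref{flow}), the invariant $m$ is bounded away from zero on a sublevel set. Take a sequence of points in this set. By Mahler's criterion, after passing to a subsequence, we can choose bases of $\Lambda$ whose Gram matrices converge to a positive definite matrix. The matrices of $\omega$ in these bases are integral, and they are bounded because $|\omega(x,x')|\leq|x||x'|$. We can thus assume that they are all equal, and then the sequence converges in $\A_D$.
\end{proof}

To compute the Levi form of $\Phi_r$ we use the bounded realisation of $\HH_g$ centred at a given point $\tau$. Identify $V$ with $\C^g$ in such a way that, at $\tau$, we have $H(x,x')=x^*x'$. A matrix $z\in\Sym_g$ of operator norm less than one corresponds to the complex structure for which $x\mapsto x-z\bar x$ is complex linear; remark that the periods $x-z\bar x$ are holomorphic in $z$. The Hermitian form at this point is
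$$ H_z(x,x')=(x-z\bar x)^*(1-z\bar z)^{-1}(x'-z\bar x')\,, $$
as its imaginary part does not depend on $z$. Expanding at $z=0$ we get
\begin{equation}\label{expansion}
H_z(x,x)=|x|^2-2\re({}^t\bar x\, z\,\bar x)+2|z\bar x|^2+O(\|z\|^3)\,.
\end{equation}
In these co-ordinates, the Levi form of a function $\varphi$ at $\tau$ is
$$ \Levi\varphi(\xi):=\frac{\partial^2}{\partial t\,\partial\bar t}\,\varphi(t\xi)\Big|_{t=0}\,,\qquad \xi\in\Sym_g\,. $$

\begin{proposition}\label{Levi}
Let $\mu$ be the finite measure on the unit sphere which has a mass $-|x|^2f'(|x|^2)$ at the point $\bar x/|x|$ for each $i=1,2$ and each non-zero $x$ in $\Lambda_i$. With the notation of Section \ref{sphere},
$$ \Levi\Phi_r(\xi)\leq (g-4r)\,\alpha(\xi)-2\beta(\xi)+g\,\Theta\,\|\xi\|^2\,. $$
\end{proposition}
\begin{proof}
Let $a=|x|^2$ and $u=\bar x/|x|$. By (\ref{expansion}), the term of $\Phi_r$ indexed by $x$ has Levi form
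$$ a^2f''(a)\,|{}^tu\xi u|^2+2af'(a)\,|\xi u|^2\,. $$
Integration by parts gives
$$ a^2f''(a)=-(\sigma+1)\,af'(a)+\pi a\,e^{-\pi a}\,. $$
Recall that $\sigma+1=g-4r$. Summing over $x$, we obtain $(g-4r)\alpha(\xi)-2\beta(\xi)$ plus the term
$$ \sum_{i=1,2}\ \sum_{0\neq x\in\Lambda_i}\pi|x|^2e^{-\pi|x|^2}\,|{}^tu\xi u|^2\leq\big(-\theta_1'(1)-\theta_2'(1)\big)\|\xi\|^2\,. $$
The claim follows from (\ref{functional}).
\end{proof}
\end{section}

\begin{section}{Concavity of the moduli space}\label{concavity}

In this section we locate the points where $\Levi\Phi_r$ has few negative eigenvalues, and we deduce Theorem \ref{main_intro}.

\begin{definition}[Concave point]
A point of $\HH_g$ is $r$-concave if, at that point, $\Levi\Phi_r$ is negative definite on a complex subspace of dimension $r(g-r)$.
\end{definition}

This notion is invariant under $Sp(\Lambda)$, so it makes sense on $\A_D$. Its relation with subvarieties is the usual minimum principle.

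\begin{criterion}\label{minimum}
Every subvariety $Z$ of $\A_D$ of codimension less than $r(g-r)$ contains a point which is not $r$-concave.
\end{criterion}
\begin{proof}
By Lemma \ref{proper}, the restriction of $\Phi_r$ to $Z$ has a minimum. Let $\tau\in\HH_g$ lie above a point of minimum, and let $\widetilde Z$ be the pre-image of $Z$ in the bounded realisation centred at $\tau$. Suppose that $\Levi\Phi_r$ is negative definite at $\tau$ on a subspace $S$ of dimension $r(g-r)$. Then $\Phi_r|_S$ is strictly plurisuperharmonic near the origin. The analytic set $\widetilde Z\cap S$ has positive dimension at the origin, so it contains a small non-constant holomorphic disc through that point. On this disc $\Phi_r$ is superharmonic, it is not constant, and it has an interior minimum. This is a contradiction.
\end{proof}

Given a complex subspace $U$ of $V$, we write $x_\perp$ for the component of $x$ orthogonal to $U$, and we define
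$$ N_i(y):=\pi\sum_{x\in\Lambda_i}|x_\perp|^2e^{-\pi y|x|^2}\,. $$

\begin{proposition}\label{nonconcave}
At a point which is not $r$-concave, there is a complex subspace $U$ of dimension $r-1$ such that
\begin{equation}\label{Nbound}
\int_1^\infty\big(N_1(y)+N_2(y)\big)\,y^\sigma\,dy\leq g^{31r}\,\Theta\,.
\end{equation}
Moreover, for at least one index $i$,
\begin{equation}\label{thetabound}
y^{r-1}\theta_i(y)\geq \tfrac12\,g^{-40r}\,\Theta\qquad\forall\, y\geq 2\,.
\end{equation}
\end{proposition}
\begin{proof}
Apply Proposition \ref{index} to the measure of Proposition \ref{Levi}. On a subspace of dimension at least $r(g-r)$ we get
$$ \Levi\Phi_r(\xi)\leq\big(g\,\Theta-g^{-30r}T_{r-1}\big)\|\xi\|^2\,. $$
The point is not $r$-concave, so $T_{r-1}\leq g^{31r}\Theta$. Let $U$ be the complex conjugate of $U_{r-1}$. Since $-f'(a)=\pi\int_1^\infty e^{-\pi ay}y^\sigma dy$, we have
$$ T_{r-1}=-\sum_{i=1,2}\ \sum_{0\neq x\in\Lambda_i}f'(|x|^2)\,|x_\perp|^2=\int_1^\infty\big(N_1(y)+N_2(y)\big)\,y^\sigma\,dy\,, $$
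and (\ref{Nbound}) follows.

By (\ref{functional}), we can pick $i$ such that $-\theta_i'(1)\leq \frac g2\Theta$. The function $\log\theta_i$ is convex, so $\theta_i(y)\geq\Theta\, e^{-g(y-1)/2}$ for $y\geq1$. Let
$$ Y:=1+\frac{80\,r\log g}{g}\,. $$
By (\ref{standing}) we have $Y\leq 1.1$, hence $\log Y\geq 0.95\,(Y-1)$; we also have $g-5r\geq0.99\,g$. Therefore
$$ \theta_i(Y)\geq g^{-40r}\,\Theta\,,\qquad Y^{g-5r}\geq g^{72r}\,. $$
Summing Lemma \ref{covariance} over a real orthonormal basis of $U$, we get
$$ -\theta_i'(y)\leq N_i(y)+\frac{r-1}{y}\,\theta_i(y)\,; $$
in other words, the derivative of $y^{r-1}\theta_i(y)$ is at least $-y^{r-1}N_i(y)$. Remark that $r-1-\sigma=5r-g$. For $y\geq Y$, using (\ref{Nbound}), we conclude that
$$ y^{r-1}\theta_i(y)\geq \theta_i(Y)-Y^{5r-g}\int_Y^\infty N_i(s)\,s^\sigma\,ds\geq\big(g^{-40r}-g^{-41r}\big)\,\Theta\,. $$
\end{proof}

We now specialise to $r=1$, so that $\sigma=g-5$ and $U=0$.

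\begin{proposition}\label{core}
Let $g\geq10^4$.
\begin{enumerate}
\item Every point where $\Phi_1\geq\frac12g^{71}$ is $1$-concave;
\item every point where $\Phi_1\leq g^{71}$ is thick.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a point which is not $1$-concave. Letting $y$ go to infinity in (\ref{thetabound}), we find $\Theta\leq2g^{40}$. Here $N_i=-\theta_i'$, so an integration by parts shows that the left hand side of (\ref{Nbound}) is equal to $2\Theta-2+\sigma\Phi_1$. Hence
$$ \Phi_1\leq\frac{g^{31}\,\Theta}{\sigma}\leq\frac{2g^{71}}{g-5}<\frac12\,g^{71}\,, $$
which proves the first item.

For the second one, let $a$ be the least squared length of a non-zero vector of $\Lambda_1$. It is attained by at least two vectors, so $f(a)\leq\frac12g^{71}$. By (\ref{flow}),
$$ (\pi a)^{g-5}\geq g^{-71}(g-6)!\geq g^{-77}g!\geq 1\,. $$
In particular $\pi a\geq1$, and so $(\pi a)^g\geq g^{-77}g!$. To finish, recall that $m(A,L)=d^{1/g}a$ and $L^g=g!\,d$.
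\end{proof}

\begin{theorem}\label{main}
Let $g\geq10^4$ and let $D$ be any type. Every subvariety of $\A_D$ of codimension at most $g-2$ contains a thick abelian variety.
\end{theorem}
\begin{proof}
By Criterion \ref{minimum}, the subvariety contains a point which is not $1$-concave. This point is thick by Proposition \ref{core}.
\end{proof}

\begin{remark}[Failure of Theorem \ref{main} in codimension $g-1$]\label{sharp}
Consider the products $E\times B$, where $E$ is an elliptic curve with a polarisation of degree $d_1$ and $B$ has type $(d_2,\dots,d_g)$. They form a subvariety of $\A_D$ of codimension $g-1$. The period lattice of $E$ has rank two and covolume $d_1$, so along this subvariety $m\leq2d_1/\sqrt3$. On the other hand, $L^g\geq g!\,d_1^g$, so a thick abelian variety has $m\geq d_1\,g^{1-77/g}/\pi e$. For $g\geq 10^4$, none of these products is thick.
\end{remark}

Proposition \ref{core} also has a topological consequence.

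\begin{theorem}\label{Lefschetz}
Let $g\geq10^4$, let $G$ be a torsion free subgroup of finite index of $Sp(\Lambda)$, and let $X:=G\backslash\HH_g$. There is a compact submanifold with boundary $K\subset X$, all of whose points are thick, such that the pair $(X,K)$ is $(g-2)$-connected.
\end{theorem}
\begin{proof}
Pick a regular value $c$ of $\Phi_1$ between $\frac12g^{71}$ and $g^{71}$, and let $K:=\{\Phi_1\leq c\}$. This set is compact by Lemma \ref{proper}, and its points are thick by Proposition \ref{core}. Outside $K$, the Levi form of $\Phi_1$ is negative definite on a subspace of dimension $g-1$. This is an open condition in the fine $C^2$ topology. We can thus perturb $\Phi_1$, away from a neighbourhood of $K$, to an exhaustion function which has the same sublevel set $K$, satisfies the same condition, and has only non-degenerate critical points outside $K$.

Let $h$ be the real Hessian at one of these critical points. There is a complex subspace $S$ of dimension $g-1$ such that $h(\xi)+h(i\xi)<0$ for every non-zero $\xi$ in $S$. If $h$ is positive semi-definite on a real subspace $P$ of $S$, then $P\cap iP=0$, so $\dim_\R P\leq g-1$. It follows that the Morse index is at least $g-1$. By Morse theory \cite[Section 3]{Mil}, up to homotopy $X$ is obtained from $K$ by attaching cells of dimension at least $g-1$.
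\end{proof}
\end{section}

\begin{section}{Modular forms, Seshadri constants and syzygies}

In this section $g\geq10^4$. The first application says that the Minkowski--Hlawka bound survives, up to a power of $g$, when we impose $g-2$ arbitrary modular equations.

\begin{corollary}\label{forms}
Let $F_1,\dots,F_k$ be Siegel modular forms of positive weight for a subgroup $G$ of finite index of $Sp(2g,\Z)$. If $k\leq g-2$, they have a common zero which is thick.
\end{corollary}
\begin{proof}
Suitable powers of the $F_i$ are sections of ample line bundles on the Satake compactification of $G\backslash\HH_g$. Their common zero locus is therefore non-empty, and each of its components has codimension at most $k$. The boundary has codimension $g$, so each component meets the interior. Apply Theorem \ref{main} to the image in $\A_g$ of one of them.
\end{proof}

For example, any $g-2$ even theta constants vanish simultaneously at some thick period matrix. In particular, there are thick principally polarised abelian varieties with a singular theta divisor.

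We now consider the Seshadri constant $\varepsilon(A,L)$, that is, the infimum of $L\cdot C/\mathrm{mult}_0C$ over the irreducible curves $C$ through the origin. We need the following two results.

\begin{theorem}[\cite{Laz}, \cite{Bau} and \cite{LPP}]\label{known}
Let $(A,L)$ be a polarised abelian $g$-fold. Then
\begin{enumerate}
\item $\varepsilon(A,L)\geq\frac\pi4\,m(A,L)$;
\item if $p\geq 0$ and $\varepsilon(A,L)>(p+2)g$, then $L$ satisfies property $(N_p)$.
\end{enumerate}
\end{theorem}

Recall that $(N_0)$ means that $L$ gives a projectively normal embedding; for $p\geq1$, property $(N_p)$ asks in addition that the ideal is generated by quadrics and has linear syzygies for $p-1$ steps.

\begin{corollary}\label{Seshadri}
Let $Z$ be an algebraic subvariety of $\A_D$ of codimension at most $g-2$. Its very general member satisfies
$$ \varepsilon(A,L)\geq\frac14\,\big(g^{-77}L^g\big)^{1/g}\,. $$
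\end{corollary}
\begin{proof}
By Theorems \ref{main} and \ref{known}, the inequality holds at one point of $Z$. For a positive rational number $t$, the condition $\varepsilon>t$ is the ampleness of a $\mathbb{Q}$-divisor on the blow up of the origin, so it is Zariski open. Intersecting countably many of these open sets we obtain the claim.
\end{proof}

Since $\varepsilon(A,L)\leq(L^g)^{1/g}$ always holds, this determines the Seshadri constant of the very general member of $Z$ up to a factor $4+o(1)$.

\begin{corollary}\label{syzygies}
If $g!\,d_1\cdots d_g>g^{77}(4(p+2)g)^g$, the locus of $\A_D$ where $L$ does not satisfy $(N_p)$ contains no subvariety of codimension at most $g-2$. If $d_1=1$, it contains one of codimension $g-1$.
\end{corollary}
\begin{proof}
By Theorem \ref{known}, the hypothesis implies that every thick point satisfies $(N_p)$, so the first claim follows from Theorem \ref{main}. If $d_1=1$, the line bundle $L$ has base points on the products of Remark \ref{sharp}.
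\end{proof}
\end{section}

\begin{section}{Subvarieties of higher codimension}

In this section the polarisation is principal, so $\Lambda_1=\Lambda_2=\Lambda$ and we drop the index $i$ from $\theta_i$ and $N_i$. Our goal is the following:

\begin{theorem}\label{higher}
Let $g\geq2$ and $r\geq1$ satisfy $g\geq800\,r\log g$, and let
$$ t:=\frac{g-80\,r\log g}{\pi e}\,. $$
Every subvariety of $\A_g$ of codimension less than $r(g-r)$ contains a point where the periods with $|x|^2\leq t$ span a real vector space of dimension at most $2r-2$.
\end{theorem}

The bound on the codimension is close to optimal. Indeed, let $B$ be the $r$-th power of the elliptic curve $\C/\Z[i]$. The subvariety $\{B\}\times\A_{g-r}$ has codimension $r(g-r)+\frac12r(r+1)$, and each of its members has $2r$ independent periods of length one.

The proof uses two elementary lemmas about lattices.

\begin{subsection}{Periods close to a subspace}
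The first lemma lets us pass from a bound on $N$ to a bound on a single period.

\begin{lemma}\label{single}
For every subspace $U$, every period $x$ and every $y>0$,
$$ N(y)\geq\frac\pi8\,|x_\perp|^2\,e^{-\pi y|x|^2}\,\theta(y)\,. $$
\end{lemma}
\begin{proof}
For a subset $F$ of $\Lambda$, write $\rho(F):=\sum_{v\in F}e^{-\pi y|v|^2}$. Take $F:=\{v\in\Lambda\mid |v_\perp|<\frac12|x_\perp|\}$. We have $N(y)\geq\frac\pi4|x_\perp|^2\rho(\Lambda\smallsetminus F)$, so we are done if $\rho(F)\leq\frac12\theta(y)$. Otherwise, remark that $F+x$ is disjoint from $F$ and that $F=-F$. Hence
$$ \rho(\Lambda\smallsetminus F)\geq\rho(F+x)=e^{-\pi y|x|^2}\sum_{v\in F}e^{-\pi y|v|^2}\cosh(2\pi y\langle v,x\rangle)\geq\frac12\,e^{-\pi y|x|^2}\theta(y)\,. $$
\end{proof}

\begin{lemma}\label{span}
Let $U$ be a real subspace of dimension $n-1$ and let $t\geq4$. Suppose that every period with $|x|^2\leq t$ is at distance less than $n^{-1-n/2}$ from $U$. Then these periods span a real vector space of dimension at most $n-1$.
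\end{lemma}
\begin{proof}
Suppose that $n$ of them are independent, and let $\Lambda'$ be the lattice they generate. Let $x_1,\dots,x_n$ be independent vectors realising the successive minima of $\Lambda'$. They satisfy $|x_k|^2\leq t$ and, by Minkowski's second theorem,
$$ |x_1|\cdots|x_n|\leq n^{n/2}\,\mathrm{covol}(\Lambda')\leq n^{n/2}\,|x_1\wedge\cdots\wedge x_n|\,. $$
The unit vectors $v_k:=x_k/|x_k|$ thus satisfy $|v_1\wedge\cdots\wedge v_n|\geq n^{-n/2}$.

Each $x_k$ has an integer multiple whose length lies between $\frac12\sqrt t\geq1$ and $\sqrt t$, so $\dist(v_k,U)<n^{-1-n/2}$. The orthogonal projections of the $v_k$ to $U$ are dependent. Replacing the $v_k$ with their projections one at a time, we find
$$ |v_1\wedge\cdots\wedge v_n|\leq\sum_{k=1}^n\dist(v_k,U)<n^{-n/2}\,, $$
a contradiction.
\end{proof}
\end{subsection}

\begin{subsection}{Proof of Theorem \ref{higher}}
By Criterion \ref{minimum}, the subvariety contains a point which is not $r$-concave. We work at this point, with the subspace $U$ given by Proposition \ref{nonconcave}, and we evaluate everything at $y=e$.

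The function $N$ is non-increasing, and $(e-\frac1g)^\sigma\geq\frac12e^\sigma$. Restricting the integral in (\ref{Nbound}) to the interval $[e-\frac1g,e]$, we get
$$ N(e)\leq2g\,e^{-\sigma}g^{31r}\,\Theta\leq g^{34r}e^{-g}\,\Theta\,. $$
On the other hand, (\ref{thetabound}) gives $\Theta\leq2e^{r-1}g^{40r}\theta(e)\leq g^{41r}\theta(e)$. Therefore
$$ N(e)\leq g^{75r}e^{-g}\,\theta(e)\,. $$
Let $x$ be a period with $|x|^2\leq t$. By Lemma \ref{single},
$$ |x_\perp|^2\leq\frac8\pi\,g^{75r}e^{\pi et-g}=\frac8\pi\,g^{-5r}\leq g^{-4r}\,. $$
Finally, let $n:=2r-1$. The subspace $U$ has real dimension $n-1$; we have $t\geq4$ by (\ref{standing}), and $g^{-2r}<n^{-1-n/2}$ because $n<g$ and $1+n/2\leq 2r$. The theorem now follows from Lemma \ref{span}. \qed
\end{subsection}
\end{section}

\end{document}
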